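\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,geometry,amssymb,amsthm,amsmath}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}
\renewcommand{\hat}[1]{\widehat{#1}}
\renewcommand{\bar}[1]{\overline{#1}}
\renewcommand{\epsilon}{\varepsilon}

\title{Second-order speed of the $N$-branching random walk\\ with $\alpha$-stable spine}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
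We study a branching random walk in which only the $N$ highest individuals of each generation reproduce, and whose spine is attracted to a stable law of index $\alpha\in(0,2]$ and positivity parameter $\rho\in(0,1)$. Mallein found the first order of its speed as $N\to\infty$. We obtain the second order: the cutoff length $\log N$ has to be increased by $(1+2\alpha\rho)\log\log N$. For $\alpha=2$ this is the term $3\log\log N$ predicted by Brunet, Derrida, Mueller and Munier. The result covers the whole domain of attraction. We give necessary and sufficient integrability conditions for the first order, for the second order, and for a formula in which the cutoff length is correct up to a bounded error.
\end{abstract}

\section{Introduction}

Fix an integer $N$ and a point process $\Xi$ on $\R$. The \emph{$N$-branching random walk} ($N$-BRW), which goes back to Brunet and Derrida \cite{BD}, is a population of $N$ individuals on the line. In one generation, each individual is replaced by children whose displacements form an independent copy of $\Xi$, and all but the $N$ highest children are then discarded. Call $x^N_n(1)\geq\dots\geq x^N_n(N)$ the positions in generation $n$. This article is about the speed
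\[
 v_N=\lim_{n\to\infty}\frac{x^N_n(1)}{n}=\lim_{n\to\infty}\frac{x^N_n(N)}{n}\quad\text{a.s.}
\]

For binary branching with light tails, B\'erard and Gou\'er\'e \cite{BG10} proved that $v_\infty-v_N$ is asymptotic to a multiple of $(\log N)^{-2}$. Brunet, Derrida, Mueller and Munier \cite{BDMM} predicted that the next term is obtained on replacing $\log N$ by $\log N+3\log\log N$. This length governs the branching Brownian motion with absorption of \cite{BBS}, and Maillard \cite{Mai} showed that it gives the right centring for the $N$-branching Brownian motion on the time scale $(\log N)^3$. Mallein \cite{Mal} extended the theorem of B\'erard and Gou\'er\'e to spines attracted to a stable law, and Ding and Shi \cite{DS} recently carried this extension over to branching L\'evy processes. For stable spines we know of no result beyond the first order.

We now state our assumptions. Writing $W=\sum_{\ell\in\Xi}e^\ell$, we suppose that
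\begin{equation}\label{A1}
 \P(\#\Xi=0)=0,\qquad \E[\#\Xi]>1,\qquad \E|\max\Xi|<\infty,\qquad \E[W]=1 .
\end{equation}
The number of children may be infinite. The third condition only says that $v_1$ is finite. Define the law of a pair $(X,\zeta)$ by
\[
 \E f(X,\zeta)=\E\Big[\sum_{\ell\in\Xi}e^\ell f(\ell,\log W)\Big],
\]
and let $S$ be the random walk with steps distributed as $X$. We assume that, for some sequence $(b_n)$,
\begin{equation}\label{A2}
 S_n/b_n\ \text{ converges in law to an $\alpha$-stable variable $Y$ with }\ \rho:=\P(Y>0)\in(0,1).
\end{equation}
We may take $b_n=t^{-1}(n)$, with $t$ an increasing bijection of $[0,\infty)$ that is regularly varying of index $\alpha$. In the notation of \cite{Mal}, $t(x)=x^\alpha/L^*(x)$. If $(Y_s)$ is the L\'evy process with $Y_1=Y$, we set
\begin{align*}
 C_*&=-\lim_{s\to\infty}\frac1s\log\P(|Y_u|\leq 1/2,\ u\leq s)\in(0,\infty),\\
 \lambda(L)&=-\lim_{n\to\infty}\frac1n\log\sup_x\P(x+S_k\in[0,L],\ 0\leq k\leq n).
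\end{align*}
The first limit exists by \cite{Mog} and the second by subadditivity. One has $\lambda(L)\sim C_*/t(L)$. As $t$ is only determined up to equivalence, a second-order expansion needs an intrinsic leading term, and $\lambda$ plays this role.

Let $U$ and $\hat U$ be the renewal functions of the strict ascending ladder heights of $S$ and of $-S$, with $U(0)=\hat U(0)=1$. They are regularly varying of indices $\alpha\rho$ and $\alpha(1-\rho)$. The length and time scales of the $N$-BRW turn out to be
\[
 L_N=\log N+\log\log N+2\log U(\log N),\qquad T_N=t(\log N)\log N .
\]
Finally, the effect of large families is measured by $\theta=(\zeta-X^+)^+$ and by the truncated moment
\[
 \Delta(x)=\E\big[F(\theta\wedge x);\,|X|\leq x\big],\qquad\text{where}\quad F(s)=s\,\hat U(X^++s)\,U(X^-+s).
\]

\begin{theorem}\label{thm:main}
Assume \eqref{A1} and \eqref{A2}. Then $v_N$ exists, and the following hold as $N\to\infty$.
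\begin{enumerate}
\item[(i)] We have $v_N\sim-C_*/t(\log N)$ if and only if $\Delta(x)=o(x)$. This is also equivalent to
\begin{equation}\label{H}
 \lim_{x\to\infty}t(x)\P(\theta>x)=0 .
\end{equation}
\item[(ii)] We have
\[
 v_N=-\lambda(\log N)+\big(\alpha(1+2\alpha\rho)C_*+o(1)\big)\frac{\log\log N}{T_N}
\]
if and only if $\Delta(x)=o(\log x)$.
\item[(iii)] We have $v_N=-\lambda(L_N)+O(1/T_N)$ if and only if $\Delta$ is bounded.
\end{enumerate}
More precisely, under \eqref{H} there are $c,C>0$ such that for all large $N$,
\begin{equation}\label{eqn:main}
 \frac{c\,\Delta(L_N/4)-C}{T_N}\leq-\lambda(L_N)-v_N\leq\frac{C(1+\Delta(L_N))}{T_N}.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:stable}
Suppose in addition that $X$ has the law of $Y$, that $\alpha\in(1,2]$ and that $\Delta$ is bounded. Then
\[
 v_N=-\frac{C_*}{\big(\log N+(1+2\alpha\rho)\log\log N+O(1)\big)^{\alpha}} .
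\]
\end{corollary}

Theorem 1.1 of \cite{Mal} is the asymptotic in (i), under the conditions $\E|\max\Xi|^2<\infty$ and $t(x)\P(\zeta-X>x)\to0$. The latter implies \eqref{H}. Since $\P(\zeta\leq-x)\leq e^{-x}$, it also implies $t(x)\P(X<-2x)\to0$. It thus restricts $Y$ to have no negative jumps, so that $\alpha>1$ and $1+2\alpha\rho=2\alpha-1$. Theorem \ref{thm:main} covers all pairs $(\alpha,\rho)$. A criterion in the spirit of (i) was found in \cite{Mal2} for the consistent maximal displacement, in the finite variance case. We do not identify the term of order $1/T_N$ in (iii).

The length $L_N$ comes from the reasoning of \cite{BDMM}. An individual near the top of a strip of width $L$ has about $e^L/(LU(L)^2)$ descendants in the strip $t(L)$ generations later, and this number is of order $N$ when $L=L_N$.

\paragraph*{Examples.}
Suppose that $\Xi$ consists of two i.i.d.\ points, or is a Poisson process of infinite total intensity, and that \eqref{A1} and \eqref{A2} hold. These are the two kinds of examples in \cite{Mal}. Then $e^\zeta=e^X+W'$, where $W'$ is integrable and independent of $X$. Hence $\theta\leq\log(1+W')$. As $F(s)\leq C(1+s)^3\hat U(X^+)U(X^-)$, the function $\Delta$ is bounded and all three formulas hold. If $Y$ has negative jumps, the intensity $e^{-x}\P(Y\in dx)$ gives such a Poisson process. If it has none, one scales $Y$ so that $\E e^{-Y}=2$ and takes two points with law $\frac12e^{-x}\P(Y\in dx)$. In both cases $X$ has the law of $Y$.

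\medskip
Section \ref{sec:rw} recalls the spinal decomposition and sharpens Mogul'ski\u\i's estimate to bounds that are exact up to constant factors for $Lt(L)$ steps. In Section \ref{sec:barrier} we use these bounds to control the survival probability above a line, and to build a surviving population of limited size. Theorem \ref{thm:main} is proved in Section \ref{sec:speed}. Throughout, $c$ and $C$ are positive constants that depend only on the law of $\Xi$ and on $t$, and $f\asymp g$ means $cg\leq f\leq Cg$.

\section{Spinal decomposition and sharp small deviations estimates}\label{sec:rw}

\subsection{The spinal decomposition}

Let $\bP_x$ be the law of the branching random walk without selection started from $x$, and $(\calF_n)$ its filtration. An individual $u$ has position $V(u)$, generation $|u|$, parent $\pi u$ and ancestors $u_0,\dots,u_{|u|}=u$. We put
\[
 V^\epsilon(u)=V(u)+\epsilon|u|,\qquad X(u)=V(u)-V(\pi u),\qquad \zeta(u)=\log\sum_{v:\,\pi v=\pi u}e^{X(v)} .
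\]

\begin{proposition}[Lyons \cite{Lyo}]\label{prop:spine}
There is a law $\hat\P_x$ on branching random walks with a distinguished ray $(w_k)$, the spine, such that for all non-negative $\calF_n$-measurable variables $\Phi(u)$,
\[
 \bE_x\Big[\sum_{|u|=n}e^{V^\epsilon(u)}\Phi(u)\Big]=e^{x+\epsilon n}\,\hat\E_x[\Phi(w_n)].
\]
Under $\hat\P_x$ the pairs $(X_k,\zeta_k)=(X(w_k),\zeta(w_k))$ are i.i.d.\ copies of $(X,\zeta)$. Let $\calG$ be generated by the spine and the positions of all its children. Given $\calG$, the siblings of the spine start independent ordinary branching random walks.
\end{proposition}

We write $\P^\epsilon_x$ for $\hat\P_x$ to indicate that $S_k$ stands for $V^\epsilon(w_k)=x+X_1+\dots+X_k+\epsilon k$. Thus $\P=\P^0_0$. We also set $\theta_k=(\zeta_k-X_k^+)^+$.

\subsection{Random walk in a strip}

We use the following classical consequences of \eqref{A2}, which apply to $-S$ as well. Let $\bar S_n=\max_{0\leq k\leq n}S_k$.

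\begin{enumerate}
\item[(F1)] $\P(|X|>x)=O(1/t(x))$, and $(S_{\lfloor ns\rfloor}/b_n)$ converges to $(Y_s)$ in the Skorokhod topology. As $\rho\in(0,1)$, the process $(Y_s)$ killed on leaving an open interval lies in any given open subinterval, at any given time $s>0$, with positive probability.
\item[(F2)] There is $d\geq1$ such that for large $n$, $\P(S_n\in[y,y+d))$ is at most $C/b_n$ for all $y$, and at least $c/b_n$ for $|y|\leq b_n$. This follows from the local limit theorems of Gnedenko and Stone \cite[\S8.4]{BGT}.
\item[(F3)] For $x\geq0$, $U(x-S_n)\ind{\bar S_n\leq x}$ is a martingale. Moreover $\P(\bar S_n=0)\asymp1/U(b_n)$, and $U\hat U\asymp t$ on $[1,\infty)$. See \cite[\S3]{CC} and \cite[\S3]{Don}, also for the regular variation of $U$ and $\hat U$.
\item[(F4)] If $a_n\to\infty$ and $a_n/b_n\to0$, then $\log\P(|S_k|\leq a_n/2,\,k\leq n)\sim-C_*n/t(a_n)$, by Mogul'ski\u\i's theorem \cite{Mog}.
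\end{enumerate}

Renewal functions are subadditive. We use without comment that $U(x)\leq C(1+x)$, that $U(x+1)\leq CU(x)$, and that $U(\kappa x)\leq2\kappa U(x)$ for $\kappa\geq1$.

Cut the walk at its strict ascending ladder epochs. By the duality lemma, each piece visits an interval $I$ of length $s$ at most $C\hat U(s)$ times on average. Hence
\begin{equation}\label{eqn:green}
 \sum_{n\geq0}\P(\bar S_n\leq x,\ S_n\in I)\leq CU(x)\hat U(s).
\end{equation}
We also have, uniformly in $x\geq 0$ and large $n$,
\begin{equation}\label{eqn:ballot}
 \P(\bar S_n\leq x)\asymp\min\big(1,U(x)/U(b_n)\big).
\end{equation}
Indeed, (F3) and Harris' inequality give $U(x)\geq U(b_n)\P(S_n\leq-b_n)\P(\bar S_n\leq x)$. Conversely, the mean number of ladder epochs after time $n$ with height at most $x$ is at most $\P(\bar S_n\leq x)U(x)$. Decomposing at the last ladder epoch up to time $n$ therefore yields $\P(\bar S_n\leq x)\geq\P(\bar S_n=0)\,U(x)\,\P(\bar S_n>x)$.

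From now on $L$ is large, $T=Lt(L)$, $B=[2L/5,3L/5]$, and $\tau$ is the exit time of $S$ from $[0,L]$. All estimates are uniform in
\begin{equation}\label{eqn:eps}
 0\leq\epsilon\leq2C_*/t(L).
\end{equation}
In particular, the drift moves the walk by $O(1)$ in $20t(L)$ steps. For $x\in[0,L]$ let
\[
 \phi^+(x)=\frac{U(L-x)}{U(L)},\qquad\phi^-(x)=\frac{\hat U(x)}{\hat U(L)},\qquad\phi=\phi^+\phi^-\asymp\min(\phi^+,\phi^-),\qquad\hat\phi(x)=\phi(L-x).
\]
By (F3), every stopping time $\sigma\leq20t(L)$ satisfies
\begin{equation}\label{eqn:stop}
 \E^\epsilon_x[\phi^\pm(S_\sigma);\,\tau>\sigma]\leq C\phi^\pm(x).
\end{equation}

\begin{lemma}\label{lem:block}
For $t(L)/20\leq n\leq20t(L)$ and $x,y\in[0,L]$,
\begin{gather}
 c\phi(x)\leq\P^\epsilon_x(\tau>n,\,S_n\in B)\leq\P^\epsilon_x(\tau>n)\leq C\phi(x),\label{eqn:a}\\
 \P^\epsilon_x(\tau>n,\,S_n\in[y,y+d))\leq C\phi(x)\hat\phi(y)/L,\label{eqn:b}\\
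 \P^\epsilon_x(\tau>n,\,S_n\in[y,y+d))\geq c\phi(x)/L\quad\text{if }y\in B.\label{eqn:c}
\end{gather}
\end{lemma}

\begin{proof}
The upper bound in \eqref{eqn:a} follows from \eqref{eqn:ballot}. For \eqref{eqn:b}, split the increments into three equal groups. The first keeps the walk from $x$ in the strip, which has probability at most $C\phi(x)$. The last, read backwards, keeps the walk $-S$ from $y$ within $O(1)$ of the strip, which has probability at most $C\hat\phi(y)$. Given these two groups, (F2) applied to the middle one gives a factor $C/L$.

It remains to prove \eqref{eqn:c}, which implies the lower bound in \eqref{eqn:a}. Let $a=40C_*$. At the cost of a bounded number of steps and a constant factor, we may assume $x\leq L-a$. It is then enough that the walk without drift stays in $[0,L-a]$ and ends in a shifted interval. So it suffices to treat $\epsilon=0$ and $y\in[L/4,3L/4]$, for $n\asymp t(L)$.

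Let $\delta>0$ be small and $m=\lfloor t(\delta L)\rfloor$. Suppose that $x\leq\delta^2L$. By \eqref{eqn:ballot}, the walk stays non-negative for $m$ steps with probability at least $c\hat U(x)/\hat U(\delta L)$. It does so and exceeds $L/2$ with probability at most $\hat U(x)/\hat U(L/2)$, by (F3). It does so and ends below $\delta^2L$ with probability at most $C\delta\hat U(x)/\hat U(\delta L)$, by \eqref{eqn:ballot} for the first half and (F2) for the second. These constants do not depend on $\delta$. Since $\hat U$ has positive index, for small $\delta$ we obtain
\[
 \P^0_x(\tau>m,\ S_m\in[\delta^2L,L/2])\geq c\phi(x).
\]
The upper boundary is symmetric. We may thus assume $x\in[\delta^2L,(1-\delta^2)L]$.

By (F1), with probability bounded below we then have $\tau>n-m$ and $|S_{n-m}-y|\leq b_m$. From there the walk ends in $[y,y+d)$ with probability at least $c/b_m$. If it also leaves the strip, one half of the last $m$ steps makes a displacement of at least $L/10$. By (F2) for the other half, this has probability at most $C\,\P(\max_{k\leq m}|S_k|\geq L/10)/b_m$, which is less than $c/(2b_m)$ for small $\delta$.
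\end{proof}

We need to iterate these bounds about $L$ times while losing only a constant factor. The law of $X$ may be lattice or singular, so we first study a smoothed walk. Let $r$ be an even integer in $[t(L)/5,5t(L)]$. Let $\Gamma$ be the path from $0$ made of $r/2$ steps of $S$, one uniform step on $(-d,0]$, and $r/2$ more steps of $S$. Call $\Gamma_*$ its endpoint, and set
\begin{equation}\label{eqn:K}
 Kf(x)=\E[f(x+\Gamma_*)\mathbf 1_J(x)],\qquad J=[-\min\Gamma,\,L-\max\Gamma].
\end{equation}
Just after the uniform step, the killed path has density $d^{-1}\P^0_x(\tau>r/2,\,S_{r/2}\in[y,y+d))$ on $[0,L]$. Reversing the last $r/2$ steps and applying Lemma \ref{lem:block} to $S$ and to $-S$, we see that $K$ has a density
\[
 K(x,y)\asymp\phi(x)\hat\phi(y)/L,\qquad x,y\in[0,L].
\]
Birkhoff's theorem \cite{Bir} states that a kernel lying between two positive constants on a probability space has positive left and right eigenfunctions, and that its normalized iterates converge uniformly and exponentially fast, with bounds depending only on the two constants. Apply it to $LK(x,y)/(\phi(x)\hat\phi(y))$ and the measure $\phi\hat\phi\,dy/L$, whose mass is of order $1$. We get $\Lambda=O(1)$ and functions $h\asymp\phi$, $\hat h\asymp\hat\phi$ with $Kh=e^{-\Lambda}h$, $\hat hK=e^{-\Lambda}\hat h$, $\int h\hat h=L$ and
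\begin{equation}\label{eqn:gap}
 \big|e^{j\Lambda}K^j(x,y)-\Pi(x,y)\big|\leq Ce^{-cj}/L\quad(j\geq1),\qquad\Pi(x,y)=h(x)\hat h(y)/L .
\end{equation}
These functions are extended by $0$ outside $[0,L]$. The next lemma is what allows us to remove the smoothing and add a drift.

\begin{lemma}\label{lem:bv}
The total variation of $h$ on $\R$ is at most $C$.
\end{lemma}

\begin{proof}
Let $h_z=h(\cdot-z)$ and $f=h_z-e^\Lambda Kh_z$. The function $h_z$ is an eigenfunction, with eigenvalue $e^{-\Lambda}$, of the operator obtained by replacing $J$ by $J+z$ in \eqref{eqn:K}. Hence $\|f\|_1\leq C|z|$. Also $\int\hat hf=0$, so \eqref{eqn:gap} gives
\[
 \|h_z-\Pi h_z\|_1=\Big\|\sum_{j\geq0}e^{j\Lambda}K^jf\Big\|_1\leq C|z| .
\]
Now $\Pi h_z=\kappa h$ for some number $\kappa$, and $\int h_z=\int h$. It follows that $|1-\kappa|\,\|h\|_1\leq C|z|$, whence $\|h_z-h\|_1\leq C|z|$ for all $z$. So $h$ is a.e.\ equal to a bounded function $\tilde h$ of variation at most $C$. As $K$ has a density, $h=e^\Lambda K\tilde h$ everywhere, and \eqref{eqn:K} expresses $h$ as an average of functions of variation at most $C$.
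\end{proof}

Let $\|f\|_*=\sum_{j\in\mathbb Z}\sup_{[j,j+1]}|f|$. By Lemma \ref{lem:bv}, for any intervals $J,J'$,
\begin{equation}\label{eqn:star}
 \|h(\cdot+y)\mathbf 1_J-h(\cdot+y')\mathbf 1_{J'}\|_*\leq C\big(1+|y-y'|+|J\triangle J'|\big).
\end{equation}

\begin{proposition}\label{prop:strip}
Let $Qf(x)=\E^\epsilon_x[f(S_r);\tau>r]$ and $g=Qh$. Then $g\asymp\phi$ and, uniformly on $[0,L]$,
\begin{equation}\label{eqn:approx}
 Qg=e^{-r\lambda(L)+O(1/L)}g,\qquad\Lambda=r\lambda(L)+O(1/L).
\end{equation}
The bounds \eqref{eqn:a}--\eqref{eqn:c} hold for every $n\geq r$ once the upper bounds are multiplied by $e^{-n\lambda(L)+Cn/T}$ and the lower bounds by $e^{-n\lambda(L)-Cn/T}$.
\end{proposition}

\begin{proof}
That $g\asymp\phi$ is \eqref{eqn:a}. Built from the same increments, $\Gamma$ and the walk with drift have endpoints, maxima and minima that differ by $O(1)$. So $\|Qh-Kh\|_*\leq C$ by \eqref{eqn:star}, and \eqref{eqn:b} gives
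\[
 |Qg-e^{-\Lambda}g|=|Q(Qh-Kh)|\leq C\phi/L\leq Cg/L .
\]
Therefore $Q^j\phi=e^{-j\Lambda+O(1+j/L)}\phi$. Write $n=jr+n'$ with $r\leq n'<2r$ and apply Lemma \ref{lem:block} to the last $n'$ steps. This proves the bounds with $\Lambda/r$ in place of $\lambda(L)$. Taking $\epsilon=0$ and $n\to\infty$ shows that $\Lambda=r\lambda(L)+O(1/L)$.
\end{proof}

In the rest of the article, $r=2\lceil t(L)/2\rceil$.

\subsection{Dependence on the width of the strip}

\begin{lemma}\label{lem:lambda}
As $L\to\infty$, we have $\lambda(L)\sim C_*/t(L)$. Moreover
\begin{align}
 |\lambda(L+y)-\lambda(L)|&\leq C(1+|y|)/T&&\text{if }|y|\leq L/2,\label{eqn:lip}\\
 \lambda(L+y)-\lambda(L)&=-(\alpha C_*+o(1))\,y/T+O(1/T)&&\text{if }y=o(L).\label{eqn:der}
\end{align}
\end{lemma}

\begin{proof}
The first claim follows from Proposition \ref{prop:strip}, from (F4) with $a_nt(a_n)=n$, and from the monotonicity of $\lambda$.

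Keep $r$ fixed, and let $K_l,\Lambda(l),h_l,\hat h_l,\Pi_l$ be the objects above for the width $l\in[L/2,2L]$. By \eqref{eqn:approx}, $\Lambda(l)=r\lambda(l)+O(1/L)$. For $l'<l$, the operator $H=K_l-K_{l'}$ is positive, and $\langle1,H1\rangle\leq l-l'$ by \eqref{eqn:K}, where $\langle f,f'\rangle=\int ff'$. The identity
\begin{equation}\label{eqn:pert}
 \langle\hat h_l,Hh_{l'}\rangle=\big(e^{-\Lambda(l)}-e^{-\Lambda(l')}\big)\langle\hat h_l,h_{l'}\rangle
\end{equation}
shows that $\Lambda$ is $C/L$-Lipschitz. This proves \eqref{eqn:lip}.

For $m\geq1$ let $I_m(l)=\langle1,K_l^m1\rangle\asymp Le^{-m\Lambda(l)}$. This function is convex, as it equals $\E(l-R)^+$, where $R$ is the range of $m$ concatenated copies of $\Gamma$. We have
\[
 I_m(l)-I_m(l')=\sum_{j=0}^{m-1}\langle1,K_l^jHK_{l'}^{m-1-j}1\rangle .
\]
By \eqref{eqn:gap} and \eqref{eqn:pert}, the $j$th term multiplied by $e^{j\Lambda(l)+(m-1-j)\Lambda(l')}$ equals
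\[
 \big(e^{-\Lambda(l)}-e^{-\Lambda(l')}\big)\langle1,\Pi_l\Pi_{l'}1\rangle+O\big((l-l')(e^{-cj}+e^{-c(m-j)})\big).
\]
The map $l\mapsto\Pi_l1$ is continuous in $L^1(\R)$, being the uniform limit of the continuous maps $e^{j\Lambda(l)}K_l^j1$. So as $l'\to l$, the last bracket tends to $\langle1,\Pi_l1\rangle=e^{m\Lambda(l)}I_m(l)(1+O(e^{-cm}))$. Since $\Lambda'=O(1/L)$, we get for a.e.\ $l$, \emph{uniformly in $m$},
\begin{equation}\label{eqn:logI}
 (\log I_m)'(l)=-m\Lambda'(l)+O(1/L).
\end{equation}
Let $l\sim L$ be a point where this holds for all $m$, and fix $m$ and a small $\delta$. Integrating \eqref{eqn:logI} and using $\Lambda(uL)\to C_*u^{-\alpha}$, we find
\[
 I_m(l\pm\delta L)/I_m(l)=\exp\big(mC_*(1-(1\pm\delta)^{-\alpha})+O(\delta)+o(1)\big).
\]
By convexity, $I_m'(l)$ lies between the two corresponding difference quotients. Letting $L\to\infty$ and then $\delta\to0$, we see that all limit points of $L(\log I_m)'(l)$ are within $C$ of $m\alpha C_*$. By \eqref{eqn:logI}, those of $-L\Lambda'(l)$ are within $C/m$ of $\alpha C_*$. As $m$ is arbitrary, $-L\Lambda'(l)\to\alpha C_*$, and \eqref{eqn:der} follows by integration.
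\end{proof}

\begin{lemma}\label{lem:exact}
If $X$ has the law of $Y$ and $\alpha>1$, then $\lambda(L)=C_*L^{-\alpha}+O(L^{-\alpha-1})$.
\end{lemma}

\begin{proof}
Take $S_k=Y_k$ and $t(x)=x^\alpha$. By scaling, $\lambda(L)\leq C_*L^{-\alpha}$. Let $Pf(x)=\E[f(x+Y_r);\,x+Y_s\in[0,L]\text{ for all }s\leq r]$. Kac's formula for the mean of a maximum, and its continuous-time limit, give
\[
 \E\Big[\sup_{s\leq r}Y_s-\bar S_r\Big]=\E[Y^+]\Big(\int_0^rs^{1/\alpha-1}ds-\sum_{k=1}^rk^{1/\alpha-1}\Big)\leq C,
\]
and likewise for the minimum. By \eqref{eqn:star}, $\|Ph-Kh\|_*\leq C$, so $P|Ph-Kh|\leq Ch/L$ by \eqref{eqn:b}. Thus $p_j=e^{j\Lambda}P^jh(L/2)$ satisfies $p_{j+1}\geq p_j-Cp_{j-1}/L$. Since $p_1\geq cp_0$, induction gives $p_{j+1}\geq(1-C'/L)p_j$ for $j\geq1$. Letting $j\to\infty$ yields $rC_*L^{-\alpha}\leq\Lambda+C/L$, and we conclude by \eqref{eqn:approx}.
\end{proof}

\section{Branching random walk with a barrier}\label{sec:barrier}

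This section studies the individuals that stay above a line of slope $-\epsilon$. As in \cite{GHS,Mal}, we add a second line at distance $L$ above the first. We compare this upper line with the total weight of a family rather than with each of its members. For $|u|\geq1$, set
\[
 \gamma(u)=L-V^\epsilon(\pi u)-\epsilon-\zeta(u),\qquad\xi(u)=\zeta(u)-X(u)\geq0,
\]
so that
\begin{equation}\label{eqn:family}
 \sum_{v:\,\pi v=\pi u}e^{V^\epsilon(v)}=e^{L-\gamma(u)},\qquad L-V^\epsilon(u)=\gamma(u)+\xi(u).
\end{equation}
Along the spine we write $\gamma_k$ and $\xi_k$. We also need the following variants of $\Delta$:
\[
 \Delta(x,s)=\E[F(\theta\wedge x);\,|X|\leq x,\ \theta\wedge x\geq s],\qquad D(x)=\sup_{s\geq1}\min(s,\Delta(x,s))\leq\min(x,\Delta(x)).
\]

\begin{lemma}\label{lem:delta}
If \eqref{H} holds, then $\Delta(x)=o(x)$ and $D(x)\geq c\Delta(x)-1$. If $D(x_N)=o(x_N)$ along a sequence $x_N\to\infty$ with $x_{N+1}\sim x_N$, then \eqref{H} holds.
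\end{lemma}

\begin{proof}
Assume \eqref{H}, and let $\delta\in(0,1)$. Distinguishing whether or not $s\leq\delta|X|$, we have $F(s)\leq C\delta|X|\,t(1+|X|)+C_\delta\, s\,t(1+s)$. Summing over dyadic ranges with (F1) and \eqref{H} gives $\Delta(x)\leq C\delta x+o(x)$. Hence $\Delta(x)=o(x)$. Next, for $s\geq1$,
\[
 \Delta(x)-\Delta(x,s)\leq\Delta(s)+4s\,\E\big[\hat U(|X|)U(s)+\hat U(s)U(|X|);\,|X|>s\big]\leq C_0s,
\]
because $U/t$ and $\hat U/t$ have negative indices. Taking $s=\Delta(x)/(2C_0)$, when this is at least $1$, gives the bound on $D$.

For the converse, the hypothesis implies $\Delta(x_N,\delta x_N)=o(x_N)$ for each $\delta\in(0,1)$. As $F(s)\geq c\,s\,t(s)$ for $s\geq1$, we get $t(x_N)\P(\theta\geq\delta x_N,|X|\leq x_N)\to0$. By (F1) and monotonicity, $\limsup_{x\to\infty}t(x)\P(\theta>x)\leq C\delta^\alpha$. Let $\delta\to0$.
\end{proof}

\subsection{An upper bound on the survival probability}

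Let $\tau^\dagger=\min\{k\geq1:S_k<0\text{ or }\gamma_k<0\}$. By \eqref{eqn:family}, $\tau^\dagger\leq\tau$ when $S_0\in[0,L]$. The next lemma measures the additional killing due to large families.

\begin{lemma}\label{lem:kill}
There are $c_1\in(0,C_*]$ and $C_1>0$ such that for $n\geq r$ and $x,y\in[0,L]$,
\[
 \P^\epsilon_x(\tau^\dagger>n,\,S_n\in[y,y+d))\leq C\exp\Big(-n\lambda(L)-n\frac{c_1D(L/4)-C_1}{T}\Big)\frac{\phi(x)\hat\phi(y)}{L}.
\]
\end{lemma}

\begin{proof}
Consider the measure $\mathbf M=\int_B\P^0_y\,dy$ and the event $E=\{\tau>r/2,\,S_{r/2}\in B\}$. We first show that
\begin{equation}\label{eqn:M}
 \mathbf M(E,\ \tau^\dagger\leq r/2)\geq cD(L/4).
\end{equation}
Fix $s\geq1$, and write $\vartheta=\theta\wedge(L/4)$ and $\Delta'=\Delta(L/4,s)$. Say that $k$ is \emph{marked} if
\[
 |X_k|\leq L/4,\qquad\vartheta_k\geq s,\qquad X_k^+\leq L-S_{k-1}<X_k^++\vartheta_k .
\]
In that case $\gamma_k<0$, and $S_{k-1}$ and $S_k$ lie in $[L/2,L]$. Let $\mathcal N$ be $\mathbf 1_E$ times the number of marked $k\in(r/8,r/4]$. For such $k$, time reversal and \eqref{eqn:a} show that $S_{k-1}$ has a density $\asymp\hat\phi$ under $\mathbf M(\,\cdot\,;\tau>k-1)$. Using \eqref{eqn:a} again after time $k$,
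\[
 \mathbf M(\mathcal N)\asymp\frac{r}{U(L)\hat U(L)}\,\E\Big[\int_0^\vartheta\hat U(X^++y)U(X^-+y)\,dy;\ |X|\leq L/4,\ \vartheta\geq s\Big]\asymp\Delta' .
\]
For $y\in[L/2,L]$, conditioning on $(X_j,\zeta_j)$ and applying \eqref{eqn:green} to $S_{j-1}$ gives
\begin{multline*}
 \sum_{j\geq1}\E^0_y[\phi(S_j);\,\tau>j,\ j\text{ marked}]\\
 \leq C\,\frac{U(L-y)}{U(L)}\,\E\big[\hat U(\vartheta)U(X^-+\vartheta);\,|X|\leq L/4,\ \vartheta\geq s\big]\leq C\phi(y)\frac{\Delta'}{s}.
\end{multline*}
By the Markov property at the earlier of two marked times, $\mathbf M(\mathcal N^2)\leq C\Delta'(1+\Delta'/s)$. The Cauchy--Schwarz inequality yields $\mathbf M(\mathcal N\geq1)\geq c\min(s,\Delta')$, which proves \eqref{eqn:M}.

Given $(X_k,\zeta_k)_{k\leq r/2}$, the starting points $y\in B$ for which $E\cap\{\tau^\dagger\leq r/2\}$ occurs form an interval. For $\epsilon=0$ its mean length is the left side of \eqref{eqn:M}, and the drift changes this length by $O(1)$. Apply this to the second half of a block of $r$ steps, and \eqref{eqn:c} to the first half. We get
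\[
 \P^\epsilon_x(\tau^\dagger\leq r<\tau,\ S_r\in B)\geq\phi(x)\,(cD(L/4)-C)/L .
\]
Since $g\asymp\phi$, \eqref{eqn:approx} then gives
\[
 \E^\epsilon_x[g(S_r);\tau^\dagger>r]\leq\exp\big(-r\lambda(L)-(cD(L/4)-C)/L\big)\,g(x).
\]
We iterate this, and apply \eqref{eqn:b} to a last stretch of between $r$ and $2r$ steps.
\end{proof}

Let $q_\epsilon(x)=\lim_n\bP_x(\exists|u|=n:V^\epsilon(u_k)\geq0,\ 0\leq k\leq n)$, which vanishes for $x<0$. In the finite variance case, bounds on $q_\epsilon$ that are exact up to a constant factor are due to B\'erard and Gou\'er\'e \cite{BG11}, under stronger moment assumptions.

\begin{proposition}\label{prop:survival}
Let $\epsilon=\lambda(L)+(c_1D(L/4)-C_1-1)/T$ and $\beta(L)=\E\hat U(\zeta^+\wedge L)$. For all $x\geq0$,
\[
 q_\epsilon(x)\leq C\beta(L)\,e^{x-L}\,\hat U(x)\,U(L)/\hat U(L).
\]
\end{proposition}

\begin{proof}
This $\epsilon$ satisfies \eqref{eqn:eps}, and we may assume $x\leq L$. Call $u$ \emph{inner} if $V^\epsilon(u_k)\geq0$ and $\gamma(u_k)\geq0$ for $1\leq k\leq|u|$. By Proposition \ref{prop:spine} and Lemma \ref{lem:kill}, the mean number of inner individuals in generation $n$ tends to $0$. So survival requires an inner individual whose children have $\gamma<0$. With $\psi(s)=e^s\P(\log W>s)=\E[e^{s-\zeta};\zeta>s]$, a union bound gives
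\[
 q_\epsilon(x)\leq Ce^{x-L}\sum_{n\geq0}e^{\epsilon n}\,\E^\epsilon_x[\psi(L-\epsilon-S_n);\,\tau^\dagger>n].
\]
By Lemma \ref{lem:kill}, the terms with $n\geq r$ add up to at most
\[
 \frac{CT\phi(x)}{L\hat U(L)}\sum_{0\leq j\leq L}\hat U(j)\psi(j-1)\leq C\beta(L)\phi(x)U(L).
\]
As $\psi(s)\leq\P(\zeta>s)$, the other terms add up to at most $C\P^\epsilon_x(\tau^\dagger\leq r,\,\gamma_{\tau^\dagger}<0)$. On this event, either $S_k\geq L/4$ for some $k<\tau\wedge r$, or $\zeta_k>L/2$ for some $k\leq\tau\wedge r$. The first case has probability at most $C\phi^-(x)$, by \eqref{eqn:stop}. The second has probability at most
\[
 \P(\zeta>L/2)\,\E^\epsilon_x[\tau\wedge r]\leq C\frac{\beta(L)}{\hat U(L)}\,\hat U(x)U(L),
\]
by Markov's inequality and \eqref{eqn:green} for $-S$.
\end{proof}

\subsection{A surviving population of limited size}

Consider finitely many independent branching random walks. An \emph{$N$-selection} is a set of individuals that contains the parent of each of its members, and whose $k$th generation, for $k\geq1$, is $\calF_k$-measurable and has at most $N$ members.

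\begin{proposition}\label{prop:selection}
Assume \eqref{H}. There is $\eta>0$ with the following property. Let $L$ be large, $\epsilon=\lambda(L)$, and
\[
 2r\leq n\leq\frac{\eta T}{1+\Delta(L+1)},\qquad0\leq z\leq\frac L{50},\qquad N\geq\frac{e^{L+2z}}{8LU(L)^2},\qquad\Theta=\frac{e^{L+z}}{U(L)} .
\]
Start branching random walks from points $x_i\in[L/4,3L/4]$ with $\Theta\leq\sum_ie^{x_i}\leq2\Theta$. Then there is an $N$-selection $\mathcal S$ such that, with probability at least $1-Ce^{-cz}$,
\begin{equation}\label{eqn:mass}
 \sum_{u\in\mathcal S,\,|u|=n}e^{V^\epsilon(u)}\ind{V^\epsilon(u)\in B}\geq c\,\Theta .
\end{equation}
\end{proposition}

\begin{proof}
Call $u$ \emph{good} if, for $1\leq k\leq|u|$,
\[
 V^\epsilon(u_k)\geq0,\quad\gamma(u_k)\geq2\log(1+\xi(u_k)),\qquad\text{and}\quad V^\epsilon(u_k)\geq L/8,\ \ \gamma(u_k)\geq L/16\ \text{ if }k\leq r.
\]
By \eqref{eqn:family}, a good individual lies in $[0,L]$ and satisfies $U(L-V^\epsilon(u))\leq Ce^{\gamma(u)/2}$. Hence
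\begin{equation}\label{eqn:brood}
 \sum_{v\text{ good},\ \pi v=\pi u}e^{V^\epsilon(v)}\phi(V^\epsilon(v))\leq Ce^{L-\gamma(u)/2}/U(L).
\end{equation}
A good individual of generation $k\geq1$ is \emph{crowded} if at least $N$ other good individuals of that generation are at or above its position. Let $\mathcal S$ be the set of good $u$ such that no $u_k$ is crowded. This is an $N$-selection. The sum in \eqref{eqn:mass} equals $Z-Z'$, where $Z$ is the same sum over all good individuals, and $Z'$ is the sum over those not in $\mathcal S$. We shall prove that
\begin{equation}\label{eqn:three}
 \bE Z\geq c\Theta,\qquad\operatorname{Var}Z\leq Ce^{-z}\Theta^2,\qquad\bE Z'\leq Ce^{-cz}\Theta .
\end{equation}
The inequalities of Chebyshev and Markov then conclude the proof. Below, $x$ is one of the $x_i$, and the constants do not depend on $\eta\leq1$. Let $G_k=\{w_k\text{ is good}\}$ and $G=G_n\cap\{S_n\in B\}$.

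\smallskip
\emph{Step 1: estimates on the spine.} As $\epsilon=\lambda(L)$ and $n\leq T$, Proposition \ref{prop:strip} says that the bounds of Lemma \ref{lem:block} hold for $e^{\epsilon m}\P^\epsilon_y$ at all times $m\in[r,n]$. Together with \eqref{eqn:stop}, this gives, for $0\leq m\leq n$,
\begin{equation}\label{eqn:S1}
 c\,e^{\epsilon m}\P^\epsilon_y(\tau>m,\,S_m\in B)\leq e^{\epsilon m}\E^\epsilon_y[\phi(S_m);\tau>m]\leq C\phi(y).
\end{equation}
We claim that for $r<k\leq n$ and $a\geq0$,
\begin{equation}\label{eqn:S2}
 e^{\epsilon k}\,\E^\epsilon_x\big[\phi^+(S_k);\ \tau>k,\ \gamma_k\leq2\log(1+\xi_k)+a\big]\leq C\eta(1+a)^3/n .
\end{equation}
Condition on $(X_k,\zeta_k)=(X,\zeta)$, and let $\vartheta=\theta\wedge(L+1)$. We have $\zeta\leq X^++\theta$ and $\zeta-X\leq\theta+|X|$. On the event considered, $L-S_{k-1}\leq L$ and $|X|\leq L+1$. It follows that $L-S_{k-1}\in[X^+,X^++s]$, where
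\[
 s=\vartheta+2\log(1+\vartheta+|X|)+a+1\leq C(1+a)\max\big(\vartheta,\log(2+|X|)\big).
\]
By \eqref{eqn:b} at time $k-1$, the left side of \eqref{eqn:S2} is at most
\[
 \frac CT\,\E[F(s);|X|\leq L+1]\leq\frac{C(1+a)^3}{T}\Big(\Delta(L+1)+\E F(\log(2+|X|))\Big).
\]
The last expectation is finite, because $F(\log(2+|X|))\leq C(1+|X|)^p$ for some $p<\alpha$. This proves \eqref{eqn:S2}.

Let $\Sigma_k=\sum_{j=1}^ke^{-\gamma_j/2}$. On $G_k$, the terms with $j\leq r$ add up to at most $re^{-L/32}$. For $j>r$, apply \eqref{eqn:S1} after time $j$ and then \eqref{eqn:S2} on each event $\{a-1\leq\gamma_j<a\}$, $a=1,2,\dots$. We obtain, for $k\leq n$,
\begin{equation}\label{eqn:S3}
 e^{\epsilon k}\,\E^\epsilon_x[(1+\Sigma_k)\phi(S_k);G_k]\leq C .
\end{equation}

\emph{Step 2: the moments of $Z$.} By (F1) and \eqref{H}, with probability at least $c$ we have $S_k\in[L/8,7L/8]$ and $\theta_k\leq L/17$ for all $k\leq r$. Then $\gamma_k\geq L/16$ and $\xi_k\leq L$ for these $k$, so $G_r$ holds. Consequently $e^{\epsilon n}\P^\epsilon_x(G_r,\tau>n,S_n\in B)\geq c$. We subtract the paths on which the condition on $\gamma_k$ fails for some $k>r$. By \eqref{eqn:S1} and \eqref{eqn:S2} with $a=0$, this leaves $e^{\epsilon n}\P^\epsilon_x(G)\geq c-C\eta$. Fixing $\eta$ small and using Proposition \ref{prop:spine}, we get $\bE Z\geq c\Theta$.

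Let $Z_i$ be the part of $Z$ that descends from $x_i$. Decompose it along the spine. By \eqref{eqn:S1} and \eqref{eqn:brood}, on $G$ we have $\E^\epsilon_{x_i}[Z_i\mid\calG]\leq Ce^L\Sigma_n/U(L)$. By \eqref{eqn:S3},
\[
 \operatorname{Var}Z\leq\sum_i\bE Z_i^2=\sum_ie^{x_i+\epsilon n}\,\E^\epsilon_{x_i}[Z_i;G]\leq C\Theta\frac{e^L}{U(L)}=Ce^{-z}\Theta^2 .
\]

\emph{Step 3: crowded individuals.} Give a spine to the tree started from $x$, and leave the other trees unchanged. The last bound in \eqref{eqn:three} will follow from
\begin{equation}\label{eqn:goal}
 e^{\epsilon n}\,\P^\epsilon_x(G,\ w_k\text{ is crowded for some }k\leq n)\leq Ce^{-cz}.
\end{equation}
An individual at $y'$ has on average at most $e^{y'-y+\epsilon m}$ descendants in $[y,\infty)$ after $m$ generations, all positions being measured by $V^\epsilon$. If $r\leq m\leq n$ and only good descendants are counted, \eqref{eqn:b} improves this to $Ce^{y'}\phi(y')(1+y)e^{-y}/(LU(L))$. We apply these bounds, with $y=S_k$, to the other initial individuals and to the siblings of the spine, and use \eqref{eqn:family}, \eqref{eqn:brood} and Markov's inequality. Note that $N\geq ce^{L+2z}/L^3$. On $G$, the conditional probability given $\calG$ that $w_k$ is crowded is at most $CrL^3e^{-L/8}$ if $k\leq r$. These times contribute at most $Ce^{-z}$ to \eqref{eqn:goal}. For $k>r$, it is at most
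\begin{equation}\label{eqn:crowd}
 Ce^{-z}(1+\Sigma_{k-r})(1+S_k)e^{-S_k}+CL^3e^{-2z}\sum_{k-r<j\leq k}e^{-\gamma_j-S_k}.
\end{equation}

By \eqref{eqn:b}, $\E^\epsilon_y[(1+S_r)e^{-S_r}\phi(S_r);\tau>r]\leq C\phi(y)/T$. Use \eqref{eqn:S1} after time $k$, this bound between times $k-r$ and $k$, and \eqref{eqn:S3} up to time $k-r$. The first term of \eqref{eqn:crowd} then contributes at most $Ce^{-z}/T$ for each $k$, hence at most $Ce^{-z}$ in all.

The second term matters only when the spine crosses the strip quickly. Let $E$ be the event that $\gamma_j+S_k+z\leq10\log L$ for some $1\leq j\leq k\leq\min(j+r,n)$. Outside $E$, the second terms add up to at most $CnrL^{-7}e^{-z}\leq Ce^{-z}$. It remains to bound $e^{\epsilon n}\P^\epsilon_x(G\cap E)$, which vanishes unless $z\leq10\log L$. On $G\cap E$ there is $j>r$ with $\gamma_j\leq10\log L$ such that
\[
 \sigma=\min\{k\geq j:S_k\leq10\log L\}\leq\min(j+r,n).
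\]
We have $\phi(S_\sigma)\leq\phi^+(S_\sigma)\hat U(10\log L)/\hat U(L)$. Use \eqref{eqn:S1} after $\sigma$, \eqref{eqn:stop} between $j$ and $\sigma$, and \eqref{eqn:S2} at time $j$. Summing over $j$ gives
\[
 e^{\epsilon n}\P^\epsilon_x(G\cap E)\leq C(\log L)^4/\hat U(L)\leq CL^{-c}\leq Ce^{-cz/10}.
\]
This proves \eqref{eqn:goal}.
\end{proof}

\section{Speed of the \textit{N}-branching random walk}\label{sec:speed}

\subsection{Increasing coupling and existence of the speed}

Let $\mu_n=\sum_i\delta_{x^N_n(i)}$. For finite point measures, $\nu\preccurlyeq\mu$ means that $\nu([x,\infty))\leq\mu([x,\infty))$ for every $x$. We use the coupling of \cite{BG10,Mal}, in which individuals of equal rank in two populations receive the same copy of $\Xi$. This preserves $\preccurlyeq$ among the children. If the lower population keeps at most $N$ children and the upper one keeps its $N$ highest, the order still holds. By induction, an $N$-selection whose initial configuration is $\preccurlyeq\mu_0$ can be coupled with the $N$-BRW so as to stay $\preccurlyeq\mu_n$ for all $n$.

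\begin{lemma}
Under \eqref{A1}, for any $\mu_0$, both $x^N_n(1)/n$ and $x^N_n(N)/n$ converge a.s.\ and in $L^1$ to a finite constant $v_N$ that does not depend on $\mu_0$.
\end{lemma}

\begin{proof}
We follow \cite{BG10}. By the coupling we may take $\mu_0=N\delta_0$. Then $x_n^N(1)$ is subadditive and $x^N_n(N)$ is superadditive. Both are integrable since $\E|\max\Xi|<\infty$, so Kingman's theorem gives two finite limits. Now $\mu_{n+k}$ lies between the $k$th generations of the systems started from $\delta_{x^N_n(1)}$ and from $N\delta_{x^N_n(1)}$. The former has $N$ individuals with a probability that tends to $1$ as $k\to\infty$. Hence $x^N_n(1)-x^N_n(N)$ is tight, and the limits agree.
\end{proof}

\subsection{The upper bound}

The comparison in \cite{BG10} rests on counting the points of a path from which it stays above a line. The following quantitative form of that idea loses no logarithmic factor.

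\begin{lemma}\label{lem:ub}
For all $N\geq1$ and $\epsilon\geq0$,
\[
 v_N\leq-\epsilon+N\int_0^\infty\E\big[e^{-X}q_\epsilon(X+\epsilon-s)\big]\,ds .
\]
\end{lemma}

\begin{proof}
Realize the $N$-BRW as an $N$-selection $\mathcal S$ of $N$ branching random walks started from $0$. For an individual $u$, let
\[
 R_m(u)=\max_v\min_{1\leq k\leq m}\big(V^\epsilon(v_{|u|+k})-V^\epsilon(u)\big),
\]
where $v$ runs over all descendants of $u$ in generation $|u|+m$, selected or not. This variable is independent of $\calF_{|u|}$, and its law does not depend on $u$. Take the highest $u\in\mathcal S$ in generation $n$, and put $y_j=\min_{j\leq k\leq n}V^\epsilon(u_k)$. Then $y_0\leq0$ and
\[
 y_{j+1}-y_j=(y_{j+1}-V^\epsilon(u_j))^+\leq R_{n-j}(u_j)^+\leq\sum_{v\in\mathcal S,\,|v|=j}R_{n-j}(v)^+ .
\]
Summing over $j$ gives $\bE x^N_n(1)+\epsilon n\leq N\sum_{m=1}^n\bE R_m^+$. Since $R_m^+$ is integrable and non-increasing in $m$, we get $v_N+\epsilon\leq N\int_0^\infty\lim_m\bP(R_m\geq s)\,ds$. A union bound over the first generation and dominated convergence bound the integrand by $\E\sum_{\ell\in\Xi}q_\epsilon(\ell+\epsilon-s)$. This is the claim.
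\end{proof}

Insert Proposition \ref{prop:survival} in this lemma, with $L\sim\log N$. We have $\E\hat U(X^++1)<\infty$, and $Ne^{-L_N}U(L)/\hat U(L)\asymp1/T_N$ by (F3). Therefore, whether or not \eqref{H} holds,
\begin{equation}\label{eqn:upper}
 v_N\leq-\lambda(L)-\frac{cD(L/4)}{T_N}+C\,\frac{1+\beta(L)e^{L_N-L}}{T_N}.
\end{equation}

\begin{proof}[Proof of the first inequality in \eqref{eqn:main}]
Under \eqref{H}, the bound $\zeta\leq X^++\theta$ gives $\P(\zeta>x)=O(1/t(x))$, so $\beta$ is bounded. Take $L=L_N$ in \eqref{eqn:upper} and apply Lemma \ref{lem:delta}.
\end{proof}

\subsection{The lower bound}

We cut time into blocks and show that, whatever its configuration, the population loses a bounded distance per block on average with respect to the speed $-\lambda(L_N)$. Since the $N$-BRW dominates every $N$-selection, each value of the tail of this loss can be bounded with its own strip.

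\begin{proof}[Proof of the second inequality in \eqref{eqn:main}]
Let $\Theta_N=e^{L_N}/U(L_N)$ and $f(x)=e^{\min(x,2L_N/3)}\ind{x\geq L_N/3}$. We locate a configuration $\mu$ with atoms $x(1)\geq\dots\geq x(N)$ by
\[
 A(\mu)=\max\Big\{a:\sum_if(x(i)-a)\geq\Theta_N\Big\}.
\]
With $M=\lceil\Theta_Ne^{-2L_N/3}\rceil=N^{1/3+o(1)}$, we have
\begin{equation}\label{eqn:rank}
 x(M)-2L_N/3\leq A(\mu)\leq x(M)-L_N/3 .
\end{equation}
Let $\eta$ be as in Proposition \ref{prop:selection}, and set
\[
 n=\Big\lfloor\frac{\eta T_N}{2(1+\Delta(L_N))}\Big\rfloor,\qquad\Omega=A(\mu_0)-A(\mu_n)-n\lambda(L_N).
\]
By Lemma \ref{lem:delta}, $n/t(L_N)\to\infty$. We claim that $\bE\Omega^+\leq C$, uniformly in $\mu_0$. By translation, assume $A(\mu_0)=0$.

Let $1\leq z\leq L_N/100$ and $L=L_N-2z$, so that $\Theta=e^{L+z}/U(L)\leq\Theta_N$. Remove the atoms of $\mu_0$ below $L_N/3$, and lower those above $2L_N/3$ to $2L_N/3$. Each remaining atom has weight $e^{x_i}\leq\Theta$, so we can remove further atoms until the total weight is in $[\Theta,2\Theta]$. All hypotheses of Proposition \ref{prop:selection} then hold. For a fixed $C$ and large $N$, the interval $B+z+C$ lies in $[L_N/3,2L_N/3]$. Since $e^z\Theta\geq\Theta_N$, the coupling shows that \eqref{eqn:mass} implies $A(\mu_n)\geq-n\lambda(L)-z-C$. By \eqref{eqn:lip}, $n(\lambda(L)-\lambda(L_N))\leq Cz$. Thus
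\begin{equation}\label{eqn:tail}
 \bP(\Omega>Cz)\leq Ce^{-cz},\qquad1\leq z\leq L_N/100 .
\end{equation}

Larger losses need only a crude bound. Choose $R>0$ with $\E\#\{\ell\in\Xi:\ell\geq-R\}>1$. In a given generation, let $\Xi_1,\dots,\Xi_M$ be the point processes of the $M$ highest individuals. The $M$th position falls by at most $\sum_{i\leq M}|\max\Xi_i|$. It falls by more than $R$ only if these processes have fewer than $M$ points in $[-R,\infty)$ altogether. Conditionally on any one $\Xi_i$, this has probability at most $Ce^{-cM}$, by Chernoff's bound for the others. With \eqref{eqn:rank}, we get
\[
 \bE(\Omega-L_N-Rn)^+\leq CnMe^{-cM}.
\]
Together with \eqref{eqn:tail}, this gives $\bE\Omega^+\leq C+C(L_N+Rn)e^{-cL_N}+CnMe^{-cM}\leq C$, as claimed.

By the Markov property, $\bE x^N_{jn}(1)\geq\bE A(\mu_{jn})\geq A(\mu_0)-j(n\lambda(L_N)+C)$. Letting $j\to\infty$ yields $v_N\geq-\lambda(L_N)-C/n$.
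\end{proof}

\subsection{The three equivalences}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:delta}, \eqref{H} is equivalent to $\Delta(x)=o(x)$. When they hold, \eqref{eqn:main} and Lemma \ref{lem:lambda} give $v_N\sim-C_*/t(\log N)$. Conversely, assume this asymptotic, and take $L=L_N+\log\log N$ in \eqref{eqn:upper}. Since $\beta(L)\leq CL$, we obtain $D(L/4)=o(L)$ along this sequence, and Lemma \ref{lem:delta} gives \eqref{H}. This proves (i).

By (i), each of the statements in (ii) and (iii) implies \eqref{H}, so we may use \eqref{eqn:main}. As $\Delta$ is non-decreasing, (iii) follows at once. Finally $L_N-\log N\sim(1+2\alpha\rho)\log\log N$, so \eqref{eqn:der} gives
\[
 \lambda(L_N)=\lambda(\log N)-\big(\alpha(1+2\alpha\rho)C_*+o(1)\big)\frac{\log\log N}{T_N}.
\]
The expansion in (ii) therefore means that $v_N+\lambda(L_N)=o(\log\log N/T_N)$. By \eqref{eqn:main}, this holds if and only if $\Delta(x)=o(\log x)$.
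\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stable}]
Here $\P(S_n>0)=\rho$ for all $n\geq1$, so $\P(\bar S_n=0)\asymp n^{-\rho}$ by Sparre Andersen's formula. By (F3), $U(x)\asymp x^{\alpha\rho}$ for $x\geq1$, whence $L_N=\log N+(1+2\alpha\rho)\log\log N+O(1)$. The result follows from Theorem \ref{thm:main}(iii) and Lemma \ref{lem:exact}.
\end{proof}

\end{document}
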